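\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\vre}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}

\title[Stationary measures without a first moment]{Stationary measures on homogeneous spaces and tori without a first moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

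\begin{document}

\begin{abstract}
Let $\Lambda$ be a lattice in a simple real Lie group $G$ and let $\mu$ be a Zariski dense probability measure on $G$. We prove that Haar measure is the only non-atomic $\mu$-stationary probability measure on $G/\Lambda$ when the mean of $\log\|\Ad g\|$, truncated at $R$, is $o(\log R)$ along a sequence. This allows an infinite first moment. We show that the statement is false without a moment condition, for every non-compact $G$ and every $\Lambda$, and that there is no weakest moment condition. For the torus $\TT^d$ we prove the corresponding statement with no moment condition at all.
\end{abstract}

\maketitle

\section{Introduction}
This paper examines how far the classification of stationary measures due to Benoist and Quint depends on the tail of the random walk.

\subsection{Motivation and principal results}
Let $G$ be a connected non-compact real Lie group with finite center and simple Lie algebra $\g$, let $\Lambda$ be a lattice in $G$, and let $X=G/\Lambda$. For $g\in G$ put $|g|=\log\|\Ad g\|$.

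\begin{thm}\label{thm:main}
Let $\mu$ be a Zariski dense probability measure on $G$ such that
\begin{equation}\label{eq:H}
\liminf_{R\to\infty}\ \frac1{\log R}\int_G\min(|g|,R)\,d\mu(g)=0 .
\end{equation}
Then every $\mu$-stationary probability measure on $X$ is $\Gamma_\mu$-invariant. The only non-atomic one is the Haar measure.
\end{thm}

Here $\Gamma_\mu$ is the group generated by $\supp\mu$, and $\mu$ is \emph{Zariski dense} if $\Ad\Gamma_\mu$ is Zariski dense in $\Ad G$. A measure $\nu$ is \emph{$\mu$-stationary} if $\mu*\nu=\nu$. Following Furstenberg \cite{F2}, we call $\mu$ \emph{stiff} if all its stationary probability measures on $X$ are $\Gamma_\mu$-invariant. Nothing is lost by our restrictions on $G$: a finite index subgroup of the center always acts trivially on $X$, and compact groups are covered by \cite[Lemma 8.4]{BQ}.

Benoist and Quint proved Theorem \ref{thm:main} for compactly supported $\mu$ \cite[Theorem 1.1]{BQ}, and raised the question of weakening this hypothesis \cite[Question 2]{BQs}. Eskin and Lindenstrauss \cite{EL} extended the classification, in a more general setting, to measures with a finite first moment $\int|g|\,d\mu$. B\'enard and de Saxc\'e \cite{BS} obtained recurrence and equidistribution under the same condition. B\'enard and He \cite{BH} gave another proof, with equidistribution in law, under an exponential moment. To our knowledge a finite first moment was the weakest moment condition available. Theorem \ref{thm:main} goes beyond it.

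\begin{cor}\label{cor:main}
The conclusions of Theorem \ref{thm:main} hold for a Zariski dense $\mu$ in each of the following cases:
\begin{itemize}
\item[a)] $t\,\mu\{|g|>t\}\to0$ as $t\to\infty$;
\item[b)] $\displaystyle\int_G\frac{|g|}{\log(2+|g|)}\,d\mu(g)<\infty$.
\end{itemize}
\end{cor}

For an example with infinite first moment, take $G=\SL_2(\R)$, a hyperbolic element $a$, and a Zariski dense measure which, apart from finitely many other atoms, gives to $a^n$ a mass proportional to $1/(n^2\log n)$ for $n\ge2$.

One would like to drop \eqref{eq:H} altogether. This is never possible.

\begin{thm}\label{thm:counter}
Let $\Gamma$ be a countable Zariski dense subgroup of $G$, let $\mu_0$ be a probability measure on $\Gamma$, and let $0<\vre<1$. There is a symmetric probability measure $\mu_1$ on $\Gamma$, of finite Shannon entropy, such that $\mu=(1-\vre)\mu_0+\vre\mu_1$ has a non-atomic stationary probability measure on $X$ which is not $\Gamma_\mu$-invariant, and hence is not the Haar measure.
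\end{thm}

Nor can one hope for an optimal moment condition. A \emph{moment function} is a continuous, non-decreasing, unbounded function $\varphi:[0,\infty)\to[1,\infty)$. Call it \emph{sufficient} for $X$ if every Zariski dense $\mu$ with $\int\varphi(|g|)\,d\mu<\infty$ is stiff. By Corollary \ref{cor:main} the function $1+t/\log(2+t)$ is sufficient, and by Theorem \ref{thm:counter} some moment functions are not.

\begin{prop}\label{prop:noweakest}
If $\varphi$ is sufficient for $X$, there is a sufficient moment function $\psi$ with $\psi(t)/\varphi(t)\to0$ as $t\to\infty$.
\end{prop}

We do not know whether $1+t^\alpha$ is sufficient for some $\alpha<1$, and the proof of Theorem \ref{thm:counter} gives no estimate on the tail of $\mu_1$.

On the torus the answer is the opposite one.

\begin{thm}\label{thm:torus}
Let $d\ge2$ and let $\mu$ be any probability measure on $\SL_d(\Z)$ such that $\Gamma_\mu$ acts strongly irreducibly on $\R^d$. Then the Haar measure is the only non-atomic $\mu$-stationary probability measure on $\TT^d$.
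\end{thm}

Strong irreducibility means that every finite index subgroup acts irreducibly. Theorem \ref{thm:torus} is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} for proximal $\mu$ with an exponential moment, and is \cite[Theorem 1.3]{BQ} for finitely supported $\mu$. Here too, we know of no earlier result without a first moment.

\subsection{Strategy}
For Theorem \ref{thm:main} we show directly that the Furstenberg entropy of a stationary measure $\nu$ vanishes. This entropy is approximately the amount by which the Shannon entropy of $\nu$ at a small scale exceeds the mean entropy of its translates $g\nu$ at that scale. After averaging over scales, the entropy of $g\nu$ behaves like a convex function of $g$ on the symmetric space of $G$. A fixed point argument provides a base point which is the barycenter of its own translates. At that point convexity prevents any loss of entropy, up to a constant depending only on $G$. Passing to convolution powers removes the constant. The argument uses neither Lyapunov exponents nor the exponential drift. To identify the invariant measures we rely on \cite{BQ}.

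Several ingredients have antecedents. That the walk does not decrease dimension, for a reason of submodularity, is the interpolation step of \cite{BH}. Brown and Rodriguez Hertz \cite{BRH} relate stiffness to dimension through a formula for the Furstenberg entropy, under moment and entropy conditions. Gaussian smoothing of entropy appears in \cite{BV}. The passage from submodularity to convexity is that of Murota's L-convex functions \cite{Mu}, and for symmetric $\mu$ our base point minimizes an energy as in \cite{Co}.

For Theorem \ref{thm:torus} we use the observation of Guivarc'h and Raugi \cite{GR} that inserting a fixed word does not change the limit measures. On the torus all the inserted words are recorded by one auxiliary torus of finite dimension, on which the finitely supported theorem applies. On $G/\Lambda$ the different words act independently, by multiple mixing. This lets us prove Theorem \ref{thm:counter} by the method of records of \cite{FHTV} and \cite{EK}; see \cite{CGS} for a related construction on spaces of subgroups.

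\subsection{Structure of the paper}
Sections 2--4 contain the tools: generalities on stationary measures, the convexity inequality, and the choice of base point. Section 5 proves Theorem \ref{thm:main} and its corollary. Section 6 treats the torus. Section 7 proves Theorem \ref{thm:counter} and Proposition \ref{prop:noweakest}.

\section{Stationary measures on $G$-spaces}
{\em We recall the facts which need no moment condition. In this section $G$ is any second countable locally compact group acting continuously on a second countable locally compact space $X$.}

\subsection{Atoms and limit measures}
{\em Both lemmas below are classical; see \cite[Lemma 8.3]{BQ} and \cite{GR}.}

\begin{lem}\label{lem:max}
Let $G$ act on a set $\mathcal Y$ and let $\omega:\mathcal Y\to[0,\infty)$ be summable, with $\omega(y)=\int\omega(g^{-1}y)\,d\mu(g)$ for all $y$. Then each of the finite sets $\{\omega=c\}$, $c>0$, is preserved by $\mu$-a.e.\ $g$.
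\end{lem}

\begin{proof}
If $\omega\ne0$, the set where $\omega$ is maximal is finite and is mapped into itself by $g^{-1}$ for a.e.\ $g$. So it is preserved. Replace $\omega$ by $0$ on this set and repeat.
\end{proof}

In particular the atomic part of a stationary probability measure is $\Gamma_\mu$-invariant and is carried by finite orbits. The non-atomic part is therefore stationary.

\begin{lem}\label{lem:limit}
Suppose that $G$ is countable and discrete and that $X$ is compact. Let $\nu$ be a $\mu$-stationary probability measure and let $b_1,b_2,\dots$ be independent with law $\mu$. Almost surely there is a probability measure $\nu_b$ such that
$$b_1\cdots b_nu\,\nu\longrightarrow\nu_b$$
for $u=e$ and for every $u$ in the semigroup generated by $\supp\mu$. Moreover $\EE\,\nu_b=\nu$.
\end{lem}

\begin{proof}
For real continuous $f$, the sequence $f_n=(b_1\cdots b_n\nu)(f)$ is a bounded martingale. This gives $\nu_b$ and $\EE\,\nu_b=\nu$. Orthogonality of the increments gives $\sum_n\EE(f_{n+k}-f_n)^2\le k\|f\|_\infty^2$. The $n$-th term is at least $\mu^{*k}(u)\,\EE\big((b_1\cdots b_nu\nu)(f)-f_n\big)^2$. So if $\mu^{*k}(u)>0$, then $(b_1\cdots b_nu\nu)(f)-f_n\to0$ almost surely. Countably many $f$ and $u$ suffice.
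\end{proof}

\subsection{Furstenberg entropy}
{\em We express invariance in terms of mutual information.}

We write $H$ for Shannon entropy, $\Ent$ for differential entropy and $I$ for mutual information. We use their standard properties \cite{PW}, including the lower semicontinuity of $I$ under weak convergence of joint laws.

Let $\nu$ be a $\mu$-stationary probability measure, and let $g$ and $x$ be independent with laws $\mu$ and $\nu$. The \emph{Furstenberg entropy} \cite{F1} is
$$h_\mu(\nu)=I(g;gx)\in[0,\infty].$$

\begin{lem}\label{lem:furst}
\begin{itemize}
\item[a)] $h_\mu(\nu)=0$ if and only if $\nu$ is $\Gamma_\mu$-invariant.
\item[b)] $h_{\mu^{*n}}(\nu)=n\,h_\mu(\nu)$ for all $n\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
a) The variables $g$ and $gx$ are independent exactly when $g\nu=\nu$ for $\mu$-a.e.\ $g$, and the stabilizer of $\nu$ is closed.

b) Let $y=b_1\cdots b_nx$. Its law given $(b_1,\dots,b_n)$ depends only on the product, so
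$$h_{\mu^{*n}}(\nu)=I(b_1,\dots,b_n;y)=\sum_iI(b_i;y\mid b_1,\dots,b_{i-1}).$$
The point $b_{i+1}\cdots b_nx$ has law $\nu$ and is independent of $b_1,\dots,b_i$. Hence each term equals $h_\mu(\nu)$.
\end{proof}

\section{Entropy in vector spaces}
{\em We show that entropy at small scales, averaged over the scale, lies almost above a tangent plane when the Euclidean structure varies.}

Let $V$ be a Euclidean space of dimension $d$. Write $\lfloor v\rfloor\in\Z^d$ for the integer part of $v$ in a fixed orthonormal basis, and $\|S\|_2$ for the Hilbert--Schmidt norm. In this section $C$ denotes constants depending only on $d$.

\begin{prop}\label{prop:convex}
Let $U$ be a bounded random vector in $V$, let $W$ be a random variable with finitely many values on the same probability space, and let $J\subset\R$ be an interval of length $T>0$. There is a linear form $\lambda$ on the symmetric endomorphisms of $V$ such that, for every symmetric $S$ and every orthogonal $O$,
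$$\frac1T\int_J\Big(H\big(W,\lfloor e^rOe^SU\rfloor\big)-H\big(W,\lfloor e^rU\rfloor\big)\Big)dr\ \ge\ \lambda(S)-\frac{\|S\|_2^2}{2T}-C .$$
\end{prop}

The proof replaces the integer part by Gaussian noise. Let $Z$ be a standard Gaussian vector independent of $U$, and for $A\in\GL(V)$ put
$$\Phi(A)=I(U;AU+Z)=\Ent(AU+Z)-\Ent(Z).$$
Then $\Phi(OA)=\Phi(A)$. The function $\Phi$ is smooth. Indeed $U$ is bounded, so the density of $AU+Z$ has Gaussian decay, while its logarithm and the $A$-derivatives of its logarithm grow polynomially, locally uniformly in $A$.

\begin{lem}\label{lem:coarse}
For all $A\in\GL(V)$ we have $|\Phi(A)-H(\lfloor AU\rfloor)|\le C$.
\end{lem}

\begin{proof}
Put $N=\lfloor AU\rfloor$ and $Y=AU+Z$. The second moments of $Y-N$ and of the integer vector $N-\lfloor Y\rfloor$ are at most $C$. Hence $\Ent(Y-N)\le C$ and $H(N-\lfloor Y\rfloor)\le C$. Now use
$$\Ent(Y)\le H(N)+\Ent(Y-N),\qquad \Phi(A)\ge I(N;Y)\ge H(N)-H(N-\lfloor Y\rfloor).\qedhere$$
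\end{proof}

\begin{lem}\label{lem:submod}
Fix any orthonormal basis and put $f(a)=\Phi(e^{\diag a})$ for $a\in\R^d$. Then $0\le\partial_if\le1$, and $\partial_i\partial_jf\le0$ for $i\ne j$.
\end{lem}

\begin{proof}
Let $Y'=U+e^{-\diag a}Z$. Then
$$f(a)=I(U;Y')=\Ent(Y')-\Ent(Z)+\textstyle\sum_ia_i.$$
Decreasing $a_i$ amounts to adding independent noise to $Y'$. This decreases $I(U;Y')$ and increases $\Ent(Y')$, which gives the first assertion.

Let $\delta>0$. Put $Y=e^{\diag a}U+Z$ and $Y_i=e^{a_i}(e^{2\delta}-1)^{1/2}U_i+Z'_i$, where the $Z'_i$ are new independent standard Gaussians. A rotation of the two coordinates which involve $U_i$ turns $(Y,Y_i)$ into the observation with parameter $a+\delta e_i$, together with pure noise. Thus $I(U;Y,Y_i)=f(a+\delta e_i)$, and likewise $I(U;Y,Y_i,Y_j)=f(a+\delta e_i+\delta e_j)$ for $i\ne j$. Therefore
\begin{align*}
f(a+\delta e_i+\delta e_j)-f(a+\delta e_j)&=\Ent(Y_i\mid Y,Y_j)-\Ent(Z_i')\\
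&\le\Ent(Y_i\mid Y)-\Ent(Z_i')=f(a+\delta e_i)-f(a).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
By conditioning on $W$ and averaging the linear forms, we may suppose that $W$ is constant. Put $F(S)=\frac1T\int_J\Phi(e^re^S)\,dr$ and let $\lambda$ be the differential of $F$ at $0$. By Lemma \ref{lem:coarse} it suffices to prove
\begin{equation}\label{eq:taylor}
F(S)\ge F(0)+\lambda(S)-\|S\|_2^2/2T .
\end{equation}
Choose an orthonormal basis in which $S=\diag(s_1,\dots,s_d)$. Let $(m_{ij})$ be the Hessian, at an arbitrary point $a$, of the function
$$F(\diag a)=\frac1T\int_Jf(a+r\mathbf 1)\,dr,\qquad \mathbf 1=(1,\dots,1).$$
By Lemma \ref{lem:submod}, $m_{ij}\le0$ for $i\ne j$, and
$$\sum_jm_{ij}=\frac1T\int_J\frac{d}{dr}\,\partial_if(a+r\mathbf 1)\,dr\ge-\frac1T .$$
Hence
$$\sum_{i,j}m_{ij}s_is_j=\sum_is_i^2\sum_jm_{ij}-\frac12\sum_{i\ne j}m_{ij}(s_i-s_j)^2\ge-\frac{\|S\|_2^2}{T},$$
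and Taylor's formula gives \eqref{eq:taylor}.
\end{proof}

\section{Random walks on simple groups}
{\em We conjugate a truncation of $\mu$ so that its steps have mean zero in the symmetric space.}

We return to the group $G$ of the introduction and put $d=\dim G$. Fix a Cartan involution, with maximal compact subgroup $K$ and decomposition $\g=\mathfrak k\oplus\mathfrak p$. Give $\g$ the associated Euclidean norm; the choice of norm does not affect \eqref{eq:H}. Then $|\cdot|$ is proper and subadditive, and $|g^{-1}|=|g|$. Write
$$g=\kappa\exp s(g),\qquad\kappa\in K,\ s(g)\in\mathfrak p .$$
The map $\Ad\kappa$ is orthogonal and $\ad s(g)$ is symmetric. In the symmetric space $G/K$, with base point $o$, we have
$$|g|\le\dist(o,go)=\|s(g)\|=\|\ad s(g)\|_2\le\sqrt d\,|g| .$$
Put $M_\mu(R)=\int\min(|g|,R)\,d\mu(g)$.

Here and later we use the following consequence of \cite[Theorem 3]{T}: a Zariski dense subsemigroup of a connected semisimple algebraic group in characteristic zero contains a finitely generated Zariski dense subsemigroup.

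\begin{prop}\label{prop:balance}
Let $\mu$ be Zariski dense. There is a constant $C_\mu$ such that, for every $T\ge C_\mu$, some $k\in G$ satisfies
$$\int_{|g|\le T}s(kgk^{-1})\,d\mu(g)=0\qquad\text{and}\qquad|k|\le C_\mu\big(1+M_\mu(T)\big).$$
\end{prop}

Choose $T_0$ such that $\supp\mu\cap\{|g|<T_0\}$ generates a Zariski dense subgroup. For $q\in G/K$ put $D(q)=\int_{|g|<T_0}\dist(q,gq)\,d\mu(g)$.

\begin{lem}\label{lem:disp}
There is $t_0>0$ such that $D(q)\ge\dist(o,q)/t_0$ whenever $\dist(o,q)\ge t_0$.
\end{lem}

\begin{proof}
The curvature is non-positive, so displacement functions are convex, and so is $D$. It therefore suffices to show that $D$ is proper. If it is not, it is bounded on a geodesic ray $c$. Each convex function $t\mapsto\dist(c(t),gc(t))$ is bounded or tends to infinity. By Fatou's lemma it is bounded for $\mu$-a.e.\ $g$ with $|g|<T_0$, and these $g$ fix the endpoint of $c$. The stabilizer of this endpoint is a proper parabolic subgroup. This contradicts the choice of $T_0$.
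\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:balance}]
For $T\ge T_0$ consider the continuous vector field
$$v(q)=\int_{|g|\le T}\exp_q^{-1}(g^{-1}q)\,d\mu(g)$$
on $G/K$. Let $t=\dist(o,q)\ge t_0$ and let $\mathbf n$ be the outward radial unit vector at $q$. For $g\in G$ put $p=g^{-1}q$ and $\ell=\dist(o,go)$, so that $\dist(o,p)\le t+\ell$. Convexity of $\dist(o,\cdot)$ gives
$$\langle\mathbf n,\exp_q^{-1}p\rangle\le\dist(o,p)-t\le\ell .$$
The law of cosines in non-positive curvature reads $\dist(o,p)^2\ge t^2+\dist(q,p)^2+2t\langle\mathbf n,\exp_q^{-1}p\rangle$, and gives
$$\langle\mathbf n,\exp_q^{-1}p\rangle\le\ell+\frac{\ell^2-\dist(q,gq)^2}{2t}.$$
Use the second bound when $|g|<T_0$ and the first otherwise. With Cauchy--Schwarz and Lemma \ref{lem:disp} we obtain
$$\langle\mathbf n,v(q)\rangle\le\sqrt d\,M_\mu(T)+\frac{dT_0^2}{2t_0}-\frac t{2t_0^2}.$$
This is negative for $t=C_\mu(1+M_\mu(T))$ if $C_\mu$ is large. By Brouwer's theorem $v$ vanishes at some point $k^{-1}o$ of the ball of this radius. Apply the isometry $k$ to the equation $v(k^{-1}o)=0$, and note that $\exp_o^{-1}(h^{-1}o)=-s(h)$ for all $h\in G$.
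\end{proof}

\section{Invariance of stationary measures}
{\em We bound the Furstenberg entropy by a constant which is independent of $\mu$, and deduce Theorem \ref{thm:main}.}

\subsection{Notations}\label{sub:not}
{\em We set up partitions of the thick part of $X$.}

Give $G$ the right-invariant Riemannian metric defined by the norm on $\g$, and $X$ the quotient metric. An element $g$ acts on $X$ as an $e^{|g|}$-Lipschitz map. Let $\hgt(x)$ be the least $t\ge0$ such that no $h\ne e$ with $\dist(h,e)<e^{-t}$ fixes $x$. Conjugation by $g$ is $e^{|g|}$-Lipschitz on $G$, so
$$|\hgt(gx)-\hgt(x)|\le|g| .$$
Put $X_t=\{\hgt\le t\}$. In this section $C$ denotes constants depending only on $G$, and $T$ is larger than a constant $T_X$ depending only on $X$.

For $z\in X_{5T}$, the map $u\mapsto\exp(u)z$ is $2$-bi-Lipschitz on $\{\|u\|\le e^{-6T}\}$, and the image of this set contains the ball of radius $e^{-7T}$ about $z$. For each integer $r\ge8T$, choose a maximal $e^{-r}$-separated subset of $X_{4T}$ and a Borel nearest point map $\pi_r$ from $X_{4T}$ to this subset. For real $r$ put $\pi_r=\pi_{\lceil r\rceil}$. Comparing volumes, and using that $X$ has finite volume, we get for $8T\le r\le10T$:
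\begin{itemize}
\item[(i)] the fibers of $\pi_r$ have radius at most $e^{-r}$;
\item[(ii)] $\pi_r$ takes at most $C$ values on any set of diameter at most $2\sqrt d\,e^{-r}$;
\item[(iii)] $\pi_r$ takes at most $e^{CT}$ values in all.
\end{itemize}

\subsection{The entropy estimate}
{\em The next proposition is the main step.}

\begin{prop}\label{prop:key}
There is a constant $C_0$, depending only on $G$, with the following property. Let $T\ge T_X$, let $\mu$ be a probability measure on $G$, and let $\nu$ be a $\mu$-stationary probability measure on $X$. Let $B\subset\{|\cdot|\le T\}$ be a Borel set with $\int_Bs\,d\mu=0$. Then there is a Borel map $Y$ on $X$ with finitely many values, whose fibers meeting $X_{2T}$ have diameter at most $2e^{-9T}$, such that
\begin{multline*}
I\big(g;Y(gx)\big)\le C_0\Big(1+T\mu(B^c)+\frac1T\int_B|\gamma|^2d\mu(\gamma)\\
+\nu\{T\le\hgt\le4T\}\int_B|\gamma|\,d\mu(\gamma)\Big),
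\end{multline*}
where $g$ and $x$ are independent with laws $\mu$ and $\nu$.
\end{prop}

\begin{proof}
By Fubini's theorem there is $t\in[2T,3T]$ such that the function $p(\gamma)=\nu\{|\hgt-t|\le|\gamma|\}$ satisfies
\begin{equation}\label{eq:cut}
T\int_Bp\,d\mu\le2\,\nu\{T\le\hgt\le4T\}\int_B|\gamma|\,d\mu(\gamma).
\end{equation}
For $r\in J=[9T,10T]$ let $Y_r$ be equal to $\pi_r$ on $X_t$ and to a symbol $*$ elsewhere. We shall take $Y=Y_r$ for a suitable $r$.

If $x\in X_t$, put $W=\pi_{8T}(x)$ and write $x=\exp(U)W$ with $\|U\|\le2e^{-8T}$. Otherwise put $W=*$ and $U=0$. For $|\gamma|\le T$, let $Y_{\gamma,r}$ be equal to $\pi_r(\gamma x)$ if $x\in X_t$ and to $*$ otherwise. We claim that
\begin{equation}\label{eq:compare}
\big|H(Y_{\gamma,r})-H\big(W,\lfloor e^r\Ad(\gamma)U\rfloor\big)\big|\le C .
\end{equation}
It is enough to see that each of the two variables determines the other up to $C$ possibilities. Both detect whether $x\in X_t$, and both are constant when $x\notin X_t$. When $x\in X_t$ we have
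$$\gamma x=\exp(\Ad(\gamma)U)\,\gamma W,\qquad\gamma W\in X_{5T},\qquad\|\Ad(\gamma)U\|\le e^{-6T},$$
so the bi-Lipschitz chart at $\gamma W$ applies. The pair $(W,\lfloor e^r\Ad(\gamma)U\rfloor)$ locates $\gamma x$ in a set of diameter $2\sqrt d\,e^{-r}$, and by (ii) leaves at most $C$ values for $Y_{\gamma,r}$. Conversely, $Y_{\gamma,r}$ locates $\gamma x$ in a set of diameter $2e^{-r}$, and hence $x$ in a set of diameter $2e^{-8T}$. This leaves at most $C$ values for $W$. For each of them $\Ad(\gamma)U$ lies in a set of diameter $4e^{-r}$. This proves \eqref{eq:compare}.

The variables $Y_{\gamma,r}$ and $Y_r(\gamma x)$ agree unless exactly one of $x$ and $\gamma x$ lies in $X_t$. That event has probability at most $p(\gamma)$. By Fano's inequality and (iii),
\begin{equation}\label{eq:fano}
H(Y_r(\gamma x))\ge H(Y_{\gamma,r})-\log2-CTp(\gamma).
\end{equation}
Also $Y_{e,r}=Y_r(x)$. Put
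$$\Delta(\gamma)=\frac1T\int_J\big(H(Y_r(\gamma x))-H(Y_r(x))\big)\,dr ,$$
and let $\lambda$ be the linear form which Proposition \ref{prop:convex} attaches to $U$, $W$ and $J$. Since $\Ad\gamma=(\Ad\kappa)\,e^{\ad s(\gamma)}$, that proposition, \eqref{eq:compare} and \eqref{eq:fano} give
$$\Delta(\gamma)\ge\lambda(\ad s(\gamma))-C\big(1+|\gamma|^2/T+Tp(\gamma)\big)\qquad\text{for }\gamma\in B .$$
For $\gamma\notin B$ we have $\Delta(\gamma)\ge-CT$ by (iii).

By stationarity $Y_r(gx)$ has the same law as $Y_r(x)$. Therefore
$$\frac1T\int_JI\big(g;Y_r(gx)\big)\,dr=-\int_G\Delta\,d\mu .$$
Insert the two lower bounds for $\Delta$. The linear term integrates to zero over $B$, and \eqref{eq:cut} bounds the term involving $p$. So the required inequality holds on average over $r\in J$, and hence for some $r$.
\end{proof}

\subsection{Choice of the scale}
{\em Condition \eqref{eq:H} provides scales at which all the error terms are small.}

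\begin{prop}\label{prop:bound}
If $\mu$ is Zariski dense and satisfies \eqref{eq:H}, then $h_\mu(\nu)\le2C_0$ for every $\mu$-stationary probability measure $\nu$ on $X$.
\end{prop}

\begin{proof}
Let $R\to\infty$ along a sequence for which $M:=1+M_\mu(R)=o(\log R)$. Put
$$\vre(T)=\frac1T\int_G\min(|g|,T)^2d\mu(g),\qquad\delta(T)=\nu\{T/2\le\hgt\le5T\}.$$
Summing over the powers of two $T\in[1,R]$, we have $\sum_T\min(L,T)^2/T\le4\min(L,R)$ for all $L\ge0$, and $\sum_T\delta(T)\le4$. Hence $\sum_T(\vre(T)+M\delta(T))\le8M$. For large $R$ there are at least $\frac12\log R$ powers of two in $[\sqrt R,R]$. One of them satisfies
$$\vre(T)+M\delta(T)\le16M/\log R=o(1).$$

Let $B=\{|g|\le T/3\}$. Proposition \ref{prop:balance} gives $k$ with $\int_Bs(kgk^{-1})\,d\mu(g)=0$ and $|k|\le C_\mu M=o(\log T)$. Let $\mu'$ be the image of $\mu$ under conjugation by $k$, and put $\nu'=k\nu$ and $B'=kBk^{-1}$. Then $\nu'$ is $\mu'$-stationary. For large $R$ we have $B'\subset\{|\cdot|\le T\}$ and
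\begin{gather*}
T\mu'(G\smallsetminus B')\le9\vre(T),\qquad\frac1T\int_{B'}|\gamma|^2d\mu'\le2\vre(T)+\frac{8|k|^2}T,\\
\nu'\{T\le\hgt\le4T\}\int_{B'}|\gamma|\,d\mu'\le(1+2C_\mu)M\delta(T).
\end{gather*}
All three quantities tend to zero. Proposition \ref{prop:key}, applied to $\mu'$, $\nu'$ and $B'$, thus gives maps $Y$ with $I(g;Y(kgx))\le2C_0$ for large $R$.

A given point $z\in X$ satisfies $kz\in X_{2T}$ for large $R$. The fiber of $Y\circ k$ through $z$ then has diameter at most $2e^{|k|-9T}$, which tends to zero. Choose a point in each fiber of $Y\circ k$, and let $y_R$ be the point chosen in the fiber of $gx$. Then $y_R\to gx$ almost surely, and $I(g;y_R)\le2C_0$. By lower semicontinuity, $I(g;gx)\le2C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\nu$ be $\mu$-stationary and put $\eta=\frac12(\mu+\delta_e)$. Each $\eta^{*n}$ is Zariski dense, since its support contains that of $\mu$. It satisfies \eqref{eq:H}, since $M_{\eta^{*n}}\le nM_\mu$. By Lemma \ref{lem:furst}(b) and Proposition \ref{prop:bound}, $n\,h_\eta(\nu)\le2C_0$ for all $n$. So $h_\eta(\nu)=0$ and $\nu$ is $\Gamma_\mu$-invariant.

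Finally, by \cite[Corollary 1.2(a)]{BQ}, the only non-atomic probability measure on $X$ invariant under a Zariski dense subgroup is the Haar measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In case a), $M_\mu(R)=\int_0^R\mu\{|g|>t\}\,dt=o(\log R)$. In case b), the functions $t\mapsto\min(t,R)/\log R$, $R\ge2$, tend to zero pointwise and are bounded by a fixed multiple of $t/\log(2+t)$. Dominated convergence gives \eqref{eq:H}.
\end{proof}

\section{Random walks on tori}
{\em We reduce Theorem \ref{thm:torus} to the case of a finitely supported walk on another torus.}

\subsection{An auxiliary torus}
{\em The walk on this torus uses both left and right multiplication.}

Let $\mu$ be as in Theorem \ref{thm:torus}, let $\Gamma^+$ be the semigroup generated by $\supp\mu$ and $e$, and let $L$ be the Zariski identity component of its Zariski closure. The group $L$ acts irreducibly on $\R^d$, and it is semisimple by \cite[Lemma 8.5]{BQ}. Choose a finitely generated semigroup $\Gamma_1\subset\Gamma^+\cap L$ which contains $e$ and is Zariski dense in $L$.

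Let $A_\Z\subset M_d(\Z)$ be the additive group generated by $\Gamma_1$. It is a lattice in the real algebra $A$ spanned by $L$. Put $\widehat A=\operatorname{Hom}(A_\Z,\TT)$. This is a torus of dimension at least $2$. For $u\in A_\Z$ let $\ev_u:\widehat A\to\TT$ be evaluation at $u$.

\begin{prop}\label{prop:aux}
Let $\lambda$ be a probability measure on $\widehat A$ whose images $\ev_u\lambda$, $u\in\Gamma_1$, are all equal to one measure $\rho$. Then the restriction of $\rho$ to $\TT\smallsetminus(\Q/\Z)$ is a multiple of the Haar measure.
\end{prop}

\begin{proof}
The algebra $A$ acts faithfully and irreducibly on $\R^d$, so it is simple. Let $\Sigma$ be the finitely generated semigroup of maps $w\mapsto uwu'$ of $A$, with $u,u'\in\Gamma_1$. They preserve $A_\Z$, and they have determinant one because $L$ is connected and semisimple. A subspace invariant under a finite index subgroup of the group generated by $\Sigma$ is invariant under left and right multiplication by $L$, since $L\times L$ is Zariski connected. It is thus a two-sided ideal. So $\Sigma$ acts strongly irreducibly on $A$, and hence on the dual space, which is the Lie algebra of $\widehat A$.

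The probability measures on $\widehat A$ with $\ev_u\lambda=\rho$ for all $u\in\Gamma_1$ form a non-empty compact convex set. This set is preserved by $\Sigma$, because $\Gamma_1\Gamma_1\Gamma_1\subset\Gamma_1$. It therefore contains a measure $\lambda'$ which is stationary for the uniform measure on a finite generating set of $\Sigma$.

By the finitely supported case of Theorem \ref{thm:torus}, that is \cite[Theorem 1.3]{BQ}, the non-atomic part of $\lambda'$ is a multiple of the Haar measure. By Lemma \ref{lem:max} its atoms have finite orbits. They are torsion points, since the fixed points of a finite index subgroup form a closed subgroup of $\widehat A$ with trivial Lie algebra. The non-trivial character $\ev_e$ sends Haar measure to Haar measure and torsion points into $\Q/\Z$. As $\rho=\ev_e\lambda'$, the result follows.
\end{proof}

\subsection{Images under characters}
{\em We apply Proposition \ref{prop:aux} to the limit measures.}

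Let $\nu$ be a non-atomic $\mu$-stationary probability measure on $\TT^d$.

\begin{lem}\label{lem:subtori}
Every coset of a proper subtorus has $\nu$-measure zero.
\end{lem}

\begin{proof}
Otherwise let $j$ be the least dimension of such a coset with positive measure, so that $0<j<d$. Two distinct cosets of dimension $j$ meet in a finite union of cosets of smaller dimension, which is a null set. So $\nu$ defines a summable function on the cosets of dimension $j$. Lemma \ref{lem:max} gives a non-empty finite $\Gamma_\mu$-invariant family of them. Their tangent spaces contradict strong irreducibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $\chi:\TT^d\to\TT$ be a non-trivial character. Take a sequence $b$ for which the conclusion of Lemma \ref{lem:limit} holds, and define $\Psi_n:\TT^d\to\widehat A$ by
$$\Psi_n(x)(w)=\chi(b_1\cdots b_n\,w\,x),\qquad w\in A_\Z .$$
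Let $\lambda$ be a limit point of the measures $\Psi_n\nu$. For $u\in\Gamma_1$,
$$\ev_u\Psi_n\nu=\chi\big(b_1\cdots b_nu\,\nu\big)\longrightarrow\chi\nu_b .$$
Hence $\ev_u\lambda=\chi\nu_b$ for all $u\in\Gamma_1$. By Proposition \ref{prop:aux}, the restriction of $\chi\nu_b$ to the irrational points is a multiple of the Haar measure. Taking expectations, the same holds for $\chi\nu$. By Lemma \ref{lem:subtori}, $\chi\nu(\Q/\Z)=0$. So $\chi\nu$ is the Haar measure of $\TT$. All non-trivial Fourier coefficients of $\nu$ therefore vanish.
\end{proof}

\section{Heavy tails}
{\em We return to $X=G/\Lambda$ and prove Theorem \ref{thm:counter} and Proposition \ref{prop:noweakest}.}

\subsection{Contraction of finite sets}\label{sub:contr}
{\em Any finite part of a generic orbit can be sent into any open set.}

In \S\ref{sub:contr} and \S\ref{sub:constr} we assume that the center $Z$ of $G$ is trivial. This suffices for Theorem \ref{thm:counter}. Indeed $X\to G/Z\Lambda$ is a finite covering. A symmetric measure of finite entropy on $\Gamma Z/Z$ lifts to one on $\Gamma$, and a stationary measure on $G/Z\Lambda$ lifts to one on $X$ by spreading it uniformly on the fibers.

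\begin{prop}\label{prop:contr}
There is $y\in X$ such that, for every finite $F\subset\Gamma$ and every non-empty open $V\subset X$, some $\gamma\in\Gamma$ satisfies $\gamma Fy\cup\gamma^{-1}Fy\subset V$.
\end{prop}

We use the theorems of Howe--Moore \cite{HM} and Mozes \cite{Mo} in the following form. Let $m_X$ be the Haar probability measure. If $g_{1,n},\dots,g_{r,n}\in G$ satisfy $g_{i,n}g_{j,n}^{-1}\to\infty$ for $i\ne j$, then for all Borel sets $A_i\subset X$,
\begin{equation}\label{eq:mix}
m_X\Big(\bigcap_ig_{i,n}^{-1}A_i\Big)\longrightarrow\prod_im_X(A_i).
\end{equation}

\begin{lem}\label{lem:apart}
Let $E\subset\Gamma$ be finite. There is a sequence $t_n\to\infty$ in $\Gamma$ such that $t_nht_n\to\infty$ for all $h\in E$, and such that $t_nht_n^{-1}\to\infty$ and $t_n^{-1}ht_n\to\infty$ for all $h\in E\smallsetminus\{e\}$.
\end{lem}

\begin{proof}
The group $\Gamma$ is unbounded, since $\Ad G$ preserves no Euclidean norm. Take $a_n\to\infty$ in $\Gamma$. We shall put $t_n=\sigma a_n\sigma'$ with $\sigma,\sigma'\in\Gamma$. Passing to a subsequence, we may suppose that $\Ad a_n/\|\Ad a_n\|\to P\ne0$. Then $t_nht_n\to\infty$ provided that
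$$P\Ad(\sigma'h\sigma)P\ne0 .$$
By irreducibility of $\Ad$, this holds for some $(\sigma,\sigma')\in G\times G$.

For $h\ne e$ let $\rho_h$ be the representation of $G$, by conjugation, on the span of the conjugates of $\Ad h$ in $\operatorname{End}(\g)$. It is non-trivial, so $\|\rho_h(a_n^{\pm1})\|\to\infty$. We may suppose that $\rho_h(a_n^{\pm1})/\|\rho_h(a_n^{\pm1})\|\to P_h^\pm\ne0$. The other two requirements hold provided that
$$P_h^+\big(\Ad(\sigma'h\sigma'^{-1})\big)\ne0\qquad\text{and}\qquad P_h^-\big(\Ad(\sigma^{-1}h\sigma)\big)\ne0 .$$
Each of these holds somewhere on $G\times G$, by the definition of $\rho_h$.

We have imposed finitely many non-empty Zariski open conditions on the connected group $G\times G$. Some point of $\Gamma\times\Gamma$ satisfies them all.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contr}]
For given $F$ and $V$, the set $\Omega(F,V)$ of points $y$ for which a suitable $\gamma$ exists is open. Apply Lemma \ref{lem:apart} to $E=FF^{-1}$. Then \eqref{eq:mix} applies to the elements $e$, $t_nw$ and $t_n^{-1}w$, with $w\in F$. So for every non-empty open $V'$ and large $n$, some $y\in V'$ satisfies $t_n^{\pm1}Fy\subset V$. Thus $\Omega(F,V)$ is dense. Countably many pairs $(F,V)$ suffice, and Baire's theorem concludes the proof.
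\end{proof}

\subsection{A non-invariant stationary measure}\label{sub:constr}
{\em Each unusually large step will erase almost all the information carried by the steps to its right.}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Fix $y$ as in Proposition \ref{prop:contr}. We shall choose elements $\gamma_k\in\Gamma$ and put
$$\mu_1=\sum_{k\ge1}\frac{\delta_{\gamma_k}+\delta_{\gamma_k^{-1}}}{2k(k+1)}.$$
This measure is symmetric and has finite entropy. Realize the $\mu$-walk by an i.i.d.\ sequence $\omega=(\ell_i,b_i)_{i\ge1}$ of steps $b_i$ with \emph{levels} $\ell_i$, as follows. With probability $1-\vre$ we have $\ell_i=0$, and then $b_i$ has law $\mu_0$. With probability $\vre/k(k+1)$ we have $\ell_i=k$, and then $b_i=\gamma_k^{\pm1}$ with a fair sign.

For $k\ge1$ let $T_k<T'_k$ be the first two times at which the level is at least $k$. The probability that both of these levels equal $k$ is $(k+1)^{-2}$. Choose $n_k$ with $\mathbb P(T_k'>n_k)\le2^{-k}$, and a finite set $A_k\subset\Gamma$ containing $e$ with $n_k\,\mu_0(\Gamma\smallsetminus A_k)\le2^{-k}$. These choices do not involve the $\gamma_k$. By Borel--Cantelli, almost surely the following hold for all large $k$:
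\begin{itemize}
\item[a)] $T'_k\le n_k$;
\item[b)] the steps of level $0$ among the first $n_k$ steps belong to $A_k$;
\item[c)] the levels at times $T_k$ and $T_k'$ are not both equal to $k$.
\end{itemize}

We now define $\gamma_k$ by induction. Let $F_k$ be the finite set of products of at most $n_k$ elements of $A_k\cup\{\gamma_j^{\pm1}:j<k\}$. Apply Proposition \ref{prop:contr} to $F_k$ and a small punctured ball about $y$. We get $\gamma_k\in\Gamma$ with
\begin{equation}\label{eq:choice}
0<\dist(v\gamma_k^{\pm1}wy,\,vy)\le2^{-k}\qquad\text{for all }v,w\in F_k .
\end{equation}

Let $\tau_1<\tau_2<\cdots$ be the record times, at which the level exceeds all earlier levels, and let $k_j=\ell_{\tau_j}$. Take $j$ large and put $k=k_j$. Then $T_k=\tau_j$, and c) gives $T'_k=\tau_{j+1}$. By a) and b), for $0\le m<\tau_j$ the words
$$v=b_{m+1}\cdots b_{\tau_j-1}\qquad\text{and}\qquad w=b_{\tau_j+1}\cdots b_{\tau_{j+1}-1}$$
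belong to $F_k$. Put $z_{m,j}=b_{m+1}\cdots b_{\tau_j-1}y$. Then $z_{m,j}=vy$ and $z_{m,j+1}=v\gamma_k^{\pm1}wy$, so \eqref{eq:choice} gives
$$\dist(z_{m,j+1},z_{m,j})\le2^{-k_j}.$$
Hence $\xi_m=\lim_jz_{m,j}$ exists for every $m\ge0$, and $\xi_m=b_{m+1}\xi_{m+1}$.

Deleting the first $m$ terms of $\omega$ changes only finitely many record times. So $\xi_m$ is the same function of the shifted sequence as $\xi_0$ is of $\omega$. Thus all the $\xi_m$ have one law $\nu$, and $\xi_m$ is independent of the first $m$ terms of $\omega$. It follows that $\nu$ is $\mu$-stationary, and that $b_1\cdots b_m\nu$ is the law of $\xi_0$ given those terms. By martingale convergence, almost surely
\begin{equation}\label{eq:dirac}
b_1\cdots b_m\nu\longrightarrow\delta_{\xi_0}.
\end{equation}
For $m=\tau_j-1$ we have $z_{m,j}=y$, so $\dist(\xi_m,y)\le2^{1-k_j}$ when $j$ is large. Almost surely all the $\xi_m$ lie in $\supp\nu$. Therefore $y\in\supp\nu$.

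Suppose that $\nu$ is $\Gamma_\mu$-invariant or has an atom. In both cases $\nu\ge\nu'$ for some non-zero $\Gamma_\mu$-invariant measure $\nu'$, by Lemma \ref{lem:max} in the second case. Then \eqref{eq:dirac} gives $\delta_{\xi_0}\ge\nu'$ almost surely. So $\xi_0$ is almost surely equal to a fixed point of $\Gamma_\mu$, and this point is $y$ because $y\in\supp\nu$. But $\gamma_1y\ne y$ by \eqref{eq:choice}. This contradiction proves the theorem.
\end{proof}

\subsection{Weakening a moment condition}
{\em Proposition \ref{prop:noweakest} follows from a compactness argument.}

Let $(f_i)_{i\ge1}$ be dense in the unit ball of $C_0(X)$. For a measure $\nu$ on $X$ of mass at most one, put
$$\mathcal D(\mu,\nu)=\sum_i2^{-i}\int_G|\nu(f_i\circ g)-\nu(f_i)|\,d\mu(g).$$
This vanishes exactly when $\nu$ is $\Gamma_\mu$-invariant. Norms of measures below are total variation norms.

\begin{lem}\label{lem:stable}
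Let $\mathcal K$ be a weakly compact set of stiff probability measures on $G$, and let $\vre>0$. There is $\delta\in(0,1]$ such that $\mathcal D(\mu,\nu)\le\vre$ for all $\mu\in\mathcal K$ and all probability measures $\nu$ with $\|\mu*\nu-\nu\|\le\delta$.
\end{lem}

\begin{proof}
Otherwise there are $\mu_n\to\mu$ in $\mathcal K$ and $\nu_n\to\nu$ in the weak-$*$ topology of $C_0(X)^*$, with $\|\mu_n*\nu_n-\nu_n\|\to0$ and $\mathcal D(\mu_n,\nu_n)>\vre$. For $f\in C_0(X)$, the functions $g\mapsto\nu_n(f\circ g)$ are uniformly bounded and converge uniformly on compact sets. The $\mu_n$ are tight. Hence $\mu*\nu=\nu$ and $\mathcal D(\mu,\nu)\ge\vre$. This contradicts the stiffness of $\mu$.
\end{proof}

\begin{lem}\label{lem:closed}
There is an increasing sequence of weakly closed sets $\mathcal Z_j$ of Zariski dense probability measures with the following property. If $\mu$ is Zariski dense, one of the $\mathcal Z_j$ contains the conditioned measures $\mu(\,\cdot\mid|g|\le t)$ for all large $t$.
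\end{lem}

\begin{proof}
A subgroup of $G$ is Zariski dense if and only if it is irreducible on $\g$ and contains an element with an eigenvalue of modulus $>1$ on $\g$. Indeed Zariski dense subgroups contain loxodromic elements \cite[Theorem 6.36]{BQb}. Conversely, under these two conditions the Lie algebra of the Zariski closure is a non-zero invariant subspace of $\g$. So the tuples generating a Zariski dense subgroup form an open subset of each $G^r$.

Cover these open sets by the interiors of countably many products $K_1\times\dots\times K_r$ of compact sets contained in them. Let $\mathcal Z_j$ be the set of $\mu$ such that, for one of the first $j$ products, $\mu(K_i)\ge1/j$ for all $i$. These sets are closed and consist of Zariski dense measures. The support of a Zariski dense measure contains a tuple generating a Zariski dense subgroup, which gives the last property.
\end{proof}

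\begin{proof}[Proof of Proposition \ref{prop:noweakest}]
The set
$$\mathcal K_j=\Big\{\mu\in\mathcal Z_j:\int\varphi(|g|)\,d\mu\le j\Big\}$$
is closed and tight, hence compact, and it consists of stiff measures. Let $\delta_j$ be given by Lemma \ref{lem:stable} for $\mathcal K_j$ and $\vre=1/j$. Choose $t_j\uparrow\infty$ with $\varphi(t_j)\ge j/\delta_j$, and put
$$\psi(t)=\sup_{j\ge1}\ j^{-1/2}\min\big(\varphi(t),\varphi(t_j)\big).$$
This is a moment function. It satisfies $\psi\ge\varphi/\sqrt j$ on $[0,t_j]$ and $\psi(t_j)\ge\sqrt j/\delta_j$. Also $\psi\le\max(\varphi(t_j),\varphi/\sqrt j)$ for every $j$, so $\psi/\varphi\to0$.

Let $\mu$ be Zariski dense with $N=\int\psi(|g|)\,d\mu<\infty$, and let $\nu$ be a $\mu$-stationary probability measure. Put $\mu_j=\mu(\,\cdot\mid|g|\le t_j)$. For large $j$ we have $\mu_j\in\mathcal Z_j$ and
$$\|\mu_j-\mu\|=2\mu\{|g|>t_j\}\le\frac{2N\delta_j}{\sqrt j}\le\delta_j,\qquad\int\varphi(|g|)\,d\mu_j\le2N\sqrt j\le j .$$
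Thus $\mu_j\in\mathcal K_j$ and $\|\mu_j*\nu-\nu\|\le\delta_j$, so that $\mathcal D(\mu_j,\nu)\le1/j$. Letting $j\to\infty$ gives $\mathcal D(\mu,\nu)=0$. Hence $\mu$ is stiff.
\end{proof}

\end{document}
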